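\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\hO}{\widehat{\Omega}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[lem]{Remark}

\begin{document}

\title[Local isometries of Bergman metrics]{Local isometries of Bergman metrics and locally homogeneous bounded domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a germ of the Bergman metric determines a bounded domain up to a set of measure zero. No completeness, pseudoconvexity or boundary regularity is assumed. More precisely, every bounded domain has a canonical extension with the same Bergman space, and local holomorphic isometries extend to biholomorphisms of these extensions. As a consequence, the bounded domains with locally homogeneous Bergman metric are exactly the homogeneous bounded domains with a negligible set removed. For pseudoconvex domains we also show that a local homothety of Bergman metrics is an isometry.
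\end{abstract}

\maketitle

\section{Introduction and statements of the main results}

This paper is devoted to the following problem: {\em decide to what extent an arbitrary bounded domain is determined by a germ of its Bergman metric and, in particular, classify the bounded domains whose Bergman metric is locally homogeneous.}

\medskip

Let $\Omega\subset\C^n$ be a bounded domain, $A^2(\Omega)$ its Hilbert space of square integrable holomorphic functions and $K_\Omega$ the reproducing kernel. The Bergman metric $g_\Omega$ has K\"ahler form $\frac i2\partial\bar\partial\log K_\Omega(z,z)$. Writing $\ev_z$ for evaluation at $z$, the map
\[
\iota_\Omega:\Omega\to\PP(A^2(\Omega)^*)\cong\C P^\infty,\qquad z\mapsto[\ev_z],
\]
is injective and holomorphic, and it pulls the Fubini--Study metric back to $g_\Omega$ \cite{Ko}.

\medskip
\noindent{\em Terminology.} A {\em local isometry} from $\Omega$ to a bounded domain $\Omega'\subset\C^n$ is a holomorphic map $f:V\to\Omega'$, defined on a ball $V\subset\Omega$, with $f^*g_{\Omega'}=g_\Omega$. A closed subset $E$ of an $n$-dimensional complex manifold $X$ is {\em negligible} if it has measure zero, $X\setminus E$ is connected, and every square integrable holomorphic $n$-form on $X\setminus E$ extends to $X$. Removing such a set does not change the Bergman metric. Closed pluripolar sets are negligible \cite{Sic}.

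\medskip

Our starting point is an idea of Di Scala, Ishi and Loi \cite{DIL}. Given a homogeneous K\"ahler manifold immersed in a complex space form, they use Calabi's rigidity theorem \cite{Ca} to make its isometries act on the ambient space, and then apply the structure theorem of Dorfmeister and Nakajima \cite{DN}. Calabi's theorem is local, so a local isometry of Bergman metrics also yields a unitary operator between Bergman spaces. We show that this operator is induced by a globally defined map. In this way local symmetries generate a genuine group action, even if the metric is incomplete.

\subsection{Locally homogeneous Bergman metrics}

Lu \cite{Lu} proved that a bounded domain with complete Bergman metric of constant holomorphic sectional curvature is biholomorphic to the ball. Incomplete metrics of constant holomorphic sectional curvature were studied by Dong and Wong \cite{DW} and by Huang and Li \cite{HL}. Loi and Palmieri \cite{LP} classified the bounded domains with locally symmetric Bergman metric which are complete or pseudoconvex. Ebenfelt, Treuer and Xiao \cite{ETX} prove rigidity theorems for a Bergman metric which is locally a constant multiple of a complete Bergman metric; their work includes the locally symmetric case without pseudoconvexity.

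In all these results the local model is essentially known in advance. The locally homogeneous case is different. A homogeneous bounded domain of rank $r$ carries an $r$-parameter family of homogeneous K\"ahler metrics, which in general are not multiples of its Bergman metric, and many of them are induced from $\C P^\infty$ (see the proof of Theorem 4 in \cite{DIL}). To our knowledge this case was open. It is settled by our first theorem.

Recall that a Riemannian metric is {\em locally homogeneous} if any point can be mapped to any other by an isometry between neighbourhoods. These isometries are not assumed to be holomorphic.

\begin{thm}\label{homog}
For a bounded domain $\Omega\subset\C^n$ the following are equivalent:
\begin{itemize}
\item[(a)] $g_\Omega$ is locally homogeneous on some nonempty open subset of $\Omega$;
\item[(b)] $\Omega$ is biholomorphic to $D\setminus E$, where $D$ is a homogeneous bounded domain and $E\subset D$ is negligible.
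\end{itemize}
In this case $E$ is pluripolar if $\Omega$ is pseudoconvex, and empty if $g_\Omega$ is complete.
\end{thm}

In particular, a locally homogeneous Bergman metric on a bounded domain is automatically Einstein. Boundedness cannot be omitted, since Huang and Li \cite{HL} construct unbounded domains whose Bergman metric has constant positive holomorphic sectional curvature.

Theorem \ref{homog} gives a characterization of homogeneous domains by curvature alone. A {\em scalar curvature invariant} is a complete contraction of a tensor product of covariant derivatives (of order $\geq0$) of the curvature tensor.

\begin{cor}\label{curv}
A bounded domain is biholomorphic to a homogeneous bounded domain minus a negligible set if and only if all scalar curvature invariants of its Bergman metric are constant.
\end{cor}

\subsection{Extension of local isometries}

Mok \cite{Mok} proved that the graph of a germ of holomorphic isometry of Bergman metrics extends to an analytic subvariety, and that the germ extends to a proper isometric embedding when both metrics are complete. In equal dimensions we obtain the following statement, with no hypothesis on either domain.

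\begin{thm}\label{extension}
Let $f:V\to\Omega'$ be a local isometry between bounded domains $\Omega,\Omega'\subset\C^n$. Then $f$ and its local inverse extend to bounded holomorphic maps $F:\Omega\to\C^n$ and $G:\Omega'\to\C^n$ with the following properties.
\begin{itemize}
\item[(a)] The open sets $\Omega_0=F^{-1}(\Omega')$ and $\Omega_0'=G^{-1}(\Omega)$ have full measure in $\Omega$ and $\Omega'$ respectively, and $F:\Omega_0\to\Omega_0'$ is a biholomorphism with inverse $G$.
\item[(b)] There is a unitary operator $U:A^2(\Omega')\to A^2(\Omega)$ such that
\[
U\varphi=(\det dF)\,\varphi\circ F\quad\text{on }\Omega_0,\qquad\varphi\in A^2(\Omega').
\]
In particular $F^*g_{\Omega'}=g_\Omega$ on $\Omega_0$.
\item[(c)] For $z\in\Omega$ and $w\in\Omega'$, one has $[\ev_z\circ U]=[\ev_w]$ if and only if $F(z)=w$.
\end{itemize}
\end{thm}

\begin{rmk}
The set $\Omega_0$ may be disconnected, so (a) and (b) cannot be reached by analytic continuation inside $\Omega_0$. For example, let $\Omega$ and $\Omega'$ be the unit ball of $\C^n$, $n\geq2$, minus one or the other closed half of the sphere $|z|=1/2$. By Hartogs' theorem the identity is a local isometry, and $\Omega_0$ is the ball minus the whole sphere.
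\end{rmk}

The exceptional sets can be filled in once and for all. The next theorem is the main tool in the proof of Theorem \ref{homog}.

\begin{thm}\label{hull}
To every bounded domain $\Omega$ one can associate a connected complex manifold $\hO$, containing $\Omega$ as an open subset, with the following properties.
\begin{itemize}
\item[(a)] The set $\hO\setminus\Omega$ is negligible, and $g_\Omega$ extends to the Bergman metric of $\hO$. Bounded holomorphic functions on $\Omega$ extend to $\hO$.
\item[(b)] Every local isometry from $\Omega$ to a bounded domain $\Omega'$ extends to a biholomorphism $\hO\to\hO'$.
\item[(c)] Every germ of real holomorphic Killing field of $g_\Omega$ generates a one-parameter subgroup of $\Aut(\hO)$.
\item[(d)] The set $\hO\setminus\Omega$ is pluripolar if $\Omega$ is pseudoconvex, and empty if $g_\Omega$ is complete.
\end{itemize}
\end{thm}

We call $\hO$ the {\em Bergman hull} of $\Omega$. Thus two bounded domains are locally isometric if and only if their hulls are biholomorphic. If one of the two metrics is complete, the other domain is biholomorphic to the complete one minus a negligible set.

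\begin{rmk}
The hull need not be contained in $\C^n$ in a way compatible with the inclusion of $\Omega$. The Hartogs triangle $\{|z_1|<|z_2|<1\}$ has the bidisc as its hull, and its inclusion in $\C^2$ extends to the non-injective map $(a,b)\mapsto(ab,b)$.
\end{rmk}

Our last result allows a constant factor. When one of the two metrics is complete, it should be compared with \cite{ETX}, where Stein manifolds are also considered.

\begin{thm}\label{homothety}
Let $\Omega,\Omega'\subset\C^n$ be bounded pseudoconvex domains, $V\subset\Omega$ a ball and $f:V\to\Omega'$ a holomorphic map with $f^*g_{\Omega'}=\lambda g_\Omega$ for a constant $\lambda>0$. Then $\lambda=1$, and $f$ extends to a biholomorphism between the complements of closed pluripolar subsets of $\Omega$ and $\Omega'$.
\end{thm}

We do not know whether $\lambda=1$ holds for arbitrary bounded domains.

\medskip

Two ideas in the proof of Theorem \ref{extension} have precedents. Transporting multiplication operators by a unitary map which comes from an equality of curvatures is familiar from Cowen--Douglas theory \cite{CD}. Uniqueness in the moment problem has been used in the work on Bergman metrics of constant curvature, see \cite{HL}. Here we use the {\em joint} moments of the coordinates of both domains, so that no explicit model is needed.

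All proofs are given in the next section.

\section{Proof of the main results}

We first deduce Theorem \ref{homog} and its corollary from Theorem \ref{hull}. The deduction rests on the following result of \cite{DN}.

\medskip
\noindent{\bf Theorem A.} {\em Every connected homogeneous K\"ahler manifold is a holomorphic fibre bundle over a homogeneous bounded domain. The fibre is the product of a flat homogeneous K\"ahler manifold and a compact simply connected homogeneous K\"ahler manifold.}
\medskip

We also need to pass from Riemannian to holomorphic symmetries. This is a standard consequence of known results.

\begin{lem}\label{killing}
If a K\"ahler metric is locally homogeneous, then the germs of real holomorphic Killing fields at any point span the tangent space.
\end{lem}

\begin{proof}
The germs of Killing fields at a point span the tangent space \cite{Sin,No}. Write a neighbourhood of the point as a de Rham product $V_0\times V_1\times\dots\times V_s$ of K\"ahler manifolds, with $V_0$ flat and the other factors irreducible. A local flow of isometries preserves each de Rham distribution, so it is a product of flows on the factors. Hence the Killing fields of each $V_j$ span its tangent space at the given point.

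A locally homogeneous Ricci-flat metric is flat \cite{Sp,AK}, so $V_j$ is not hyperk\"ahler for $j\geq1$. By irreducibility its only parallel orthogonal complex structures are $\pm J$. Therefore its Killing fields are holomorphic. On $V_0$ we use the translations.
\end{proof}

\noindent{\bf Proof of Theorem \ref{homog}.}
If (b) holds, then $g_\Omega$ is the restriction of the homogeneous metric $g_D$, and (a) follows.

Assume (a). By Lemma \ref{killing} and Theorem \ref{hull}(c), the group $\Aut(\hO)$ has an open orbit. This group acts by isometries of the Bergman metric. A connected component of the open orbit is therefore a homogeneous Riemannian manifold, and so it is complete. A complete open subset of a connected Riemannian manifold is closed. Hence $\hO$ is a homogeneous K\"ahler manifold.

Let $\hO\to D$ be the fibration of Theorem A. Each fibre is covered by the product of some $\C^k$ and a compact connected complex manifold, so bounded holomorphic functions are constant on the fibres. By Theorem \ref{hull}(a) the coordinates of $\Omega$ extend to $\hO$, and they remain bounded because $\Omega$ is dense. Since they separate the points of $\Omega$, the fibres have dimension zero. Thus $\hO\cong D$, and (b) holds with $E=\hO\setminus\Omega$. The last assertion is Theorem \ref{hull}(d). \hfill$\Box$

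\medskip

\noindent{\bf Proof of Corollary \ref{curv}.}
A connected Riemannian manifold is locally homogeneous if and only if all its scalar curvature invariants are constant \cite{PTV}. Now apply Theorem \ref{homog}. \hfill$\Box$

\medskip

\noindent{\bf Proof of Theorem \ref{extension}.}
The map $f$ is an immersion between domains of the same dimension. After shrinking $V$ we may assume that it is injective.

\smallskip
{\em Step 1: the unitary operator.} This step is Calabi's rigidity theorem, written in terms of kernels. The function $\log K_\Omega(z,z)-\log K_{\Omega'}(f(z),f(z))$ is pluriharmonic on $V$, so it equals $\log|h|^2$ for a zero-free holomorphic function $h$. By polarization,
\[
K_\Omega(z,\zeta)=h(z)\overline{h(\zeta)}\,K_{\Omega'}(f(z),f(\zeta)),\qquad z,\zeta\in V.
\]
Hence the assignment $\overline{h(\zeta)}K_{\Omega'}(\cdot,f(\zeta))\mapsto K_\Omega(\cdot,\zeta)$, $\zeta\in V$, preserves inner products. By the identity theorem both families have dense span. We obtain a unitary operator $U:A^2(\Omega')\to A^2(\Omega)$ such that
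\begin{equation}\label{local}
U\varphi=h\cdot\varphi\circ f\qquad\text{on }V.
\end{equation}
The function $U1\in A^2(\Omega)$ extends $h$, and we denote it by $h$ as well.

\smallskip
{\em Step 2: multipliers.} Write $M_m$ for multiplication by $m$. Let $m$ be a bounded holomorphic function on $\Omega'$, and put $T=UM_mU^{-1}$ and $\tilde m=T1\in A^2(\Omega)$. By \eqref{local}, $T\psi=(m\circ f)\psi$ on $V$ for all $\psi\in A^2(\Omega)$. So $\tilde m$ extends $m\circ f$, and $T\psi=\tilde m\psi$ on all of $\Omega$ by the identity theorem. Since $\ev_z\circ T=\tilde m(z)\ev_z$, we have $|\tilde m(z)|\leq\|T\|$ for every $z\in\Omega$.

Apply this to the coordinates $w_1,\dots,w_n$ of $\Omega'$. Then exchange the roles of the two domains and apply it to the coordinates $z_1,\dots,z_n$ of $\Omega$. We get bounded holomorphic extensions $F$ of $f$ and $G$ of $f^{-1}$ such that
\begin{equation}\label{intertwine}
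UM_{w_j}=M_{F_j}U,\qquad UM_{G_j}=M_{z_j}U,\qquad j=1,\dots,n.
\end{equation}

\smallskip
{\em Step 3: joint moments.} Let $p$ be a holomorphic polynomial on $\C^n\times\C^n$ and let $\varphi\in A^2(\Omega')$. By \eqref{intertwine}, $U$ maps $p(G(w),w)\varphi(w)$ to $p(z,F(z))\,U\varphi(z)$. Likewise it maps $q(G(w),w)$ to $q(z,F(z))h(z)$ for any second polynomial $q$. As $U$ preserves inner products, the identity
\begin{equation}\label{moments}
\int_{\Omega'}\chi(G(w),w)\,\varphi(w)\,dV(w)=\int_\Omega\chi(z,F(z))\,U\varphi(z)\,\overline{h(z)}\,dV(z)
\end{equation}
holds for $\chi=p\bar q$. Each side is the integral of $\chi$ against a finite complex measure on $\C^{2n}$. Both measures have compact support, because $\Omega$, $\Omega'$, $F$ and $G$ are bounded. By the Stone--Weierstrass theorem the two measures coincide. So \eqref{moments} holds for every bounded Borel function $\chi$.

Take $\varphi=1$, and let $\chi$ be the indicator function of the complement of the set $\{(G(w),w):w\in\Omega'\}$. The left side of \eqref{moments} vanishes, and $|h|^2>0$ almost everywhere. Hence
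\[
F(z)\in\Omega'\quad\text{and}\quad G(F(z))=z\qquad\text{for almost every }z\in\Omega.
\]
Thus $\Omega_0$ has full measure, and $G\circ F$ is the identity on $\Omega_0$ by continuity. Using instead the complement of $\{(z,F(z)):z\in\Omega\}$, we see that $\Omega_0'$ has full measure and that $F\circ G$ is the identity on it. This proves (a).

\smallskip
{\em Step 4: identification of $U$.} Put $J=\det dF$, a holomorphic function on $\Omega$ without zeros on $\Omega_0$. In \eqref{moments} let $\chi$ depend only on its first argument, and substitute $w=F(z)$ on the left. Since $\chi$ is arbitrary, we get
\[
U\varphi\cdot\bar h=(\varphi\circ F)\,|J|^2\qquad\text{on }\Omega_0,
\]
first almost everywhere and then everywhere by continuity. The choice $\varphi=1$ gives $|h|=|J|$ on $\Omega_0$. So $h/J$ is a constant of modulus one on $V$. After multiplying $U$ by a constant we have $h=J$ on $V$, hence on $\Omega$. This gives the formula in (b). Applying it to an orthonormal basis, we find $K_\Omega(z,z)=|J(z)|^2K_{\Omega'}(F(z),F(z))$ on $\Omega_0$, so $F$ is isometric there.

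If $F(z)=w\in\Omega'$, then $\ev_z\circ U=J(z)\ev_w$ by (b). Conversely, suppose that $\ev_z\circ U=c\,\ev_w$ with $c\neq0$. Evaluating on $1$ and on the coordinate functions, and using \eqref{intertwine}, we get $h(z)=c$ and $h(z)F_j(z)=cw_j$. Thus $F(z)=w$, which proves (c). \hfill$\Box$

\medskip

For pseudoconvex domains we use two further known results. Part (i) below is the localization principle for the Bergman kernel \cite{Oh,JP}, and part (ii) is due to Pflug and Zwonek \cite{PZ}.

\medskip
\noindent{\bf Theorem B.} {\em Let $\Omega$ be a bounded pseudoconvex domain and $w_0\in\partial\Omega$.
\begin{itemize}
\item[(i)] If $B'\Subset B$ are balls centred at $w_0$, there is a constant $C$ such that $K_Y(w,w)\leq CK_\Omega(w,w)$ for every component $Y$ of $\Omega\cap B$ and all $w\in Y\cap B'$.
\item[(ii)] If $K_\Omega(w,w)$ is bounded as $w\to w_0$, then $B\setminus\Omega$ is pluripolar for some neighbourhood $B$ of $w_0$.
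\end{itemize}}

\begin{lem}\label{maximal}
Let $\Omega\subset\C^n$ be a bounded pseudoconvex domain, $N$ a connected complex manifold of dimension $n$ and $\Phi:N\to\PP(A^2(\Omega)^*)$ a holomorphic map. Suppose that $\Phi=\iota_\Omega\circ f$ on a nonempty open set $V$, where $f:V\to\Omega$ is locally biholomorphic. Then $f$ extends to a locally biholomorphic map $F:W\to\Omega$ with $\Phi=\iota_\Omega\circ F$, where $W$ is open and $N\setminus W$ is (locally) pluripolar.
\end{lem}

\begin{proof}
Outside a proper analytic subset of $N$, the map $\Phi$ has a unique holomorphic lift $\tilde\Phi$ to $A^2(\Omega)^*$ with $\tilde\Phi(x)(1)=1$. Let $F_j(x)$ be the value of $\tilde\Phi(x)$ on the $j$-th coordinate function. Then $F=f$ on $V$. Removing also the critical points of $F$, we obtain a connected open set $N^\circ\supset V$ whose complement is a proper analytic subset of $N$.

Let $W\subset N^\circ$ be the open set of points near which $F$ takes values in $\Omega$ and $\tilde\Phi=\ev_F$. It contains $V$. Let $W^*$ be the set of points of $N^\circ$ which have a neighbourhood $B$ with $B\setminus W$ pluripolar. Then $W^*$ is open and $W\subset W^*\subset\overline W$. It suffices to show that every $x\in\overline W\cap N^\circ$ lies in $W^*$, for then $W^*$ is closed in $N^\circ$ and hence equal to it.

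Use $F$ as a chart near $x$, and take small concentric balls $B'\Subset B$ about $x$ such that $\|\tilde\Phi\|$ is bounded on $B$. Let $Y$ be a component of $\Omega\cap B$ which meets $W\cap B'$. By the identity theorem $\tilde\Phi(w)=\ev_w$ on $Y$, so $Y\subset W$. If $F(x)\in\Omega$, we may take $B\subset\Omega$, and then $x\in W$.

Otherwise $F(x)\in\partial\Omega$. The function $K_\Omega(w,w)=\|\tilde\Phi(w)\|^2$ is bounded on $Y$, so $K_Y(w,w)$ is bounded on $Y\cap B'$ by Theorem B(i). Apply Theorem B(ii) to the pseudoconvex domain $Y$. It shows that every point of $\overline Y\cap B'$ has a neighbourhood in which the complement of $Y$ is pluripolar. In particular $\overline Y\cap B'$ is open in $B'$, so it is all of $B'$. Hence $x\in W^*$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{hull}.}
Consider all pairs $a=(\Omega_a,f_a)$, where $\Omega_a\subset\C^n$ is a bounded domain and $f_a$ is a local isometry from $\Omega$ to $\Omega_a$. Let $F_a$ and $U_a:A^2(\Omega_a)\to A^2(\Omega)$ be given by Theorem \ref{extension}. Define injective holomorphic isometric immersions
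\[
\kappa_a:\Omega_a\to\PP(A^2(\Omega)^*),\qquad\kappa_a(w)=[\ev_w\circ U_a^{-1}],
\]
and set
\[
\hO=\bigcup_a\kappa_a(\Omega_a).
\]
The identity map of $\Omega$ gives $\kappa_a=\iota_\Omega$, and we identify $\Omega$ with its image.

We claim that the $\kappa_a$ form an atlas. Let $a$ and $b$ be two pairs. The open sets $F_a^{-1}(\Omega_a)$ and $F_b^{-1}(\Omega_b)$ have full measure in $\Omega$, so they meet. Hence a suitable branch of $F_b\circ F_a^{-1}$ is a local isometry from $\Omega_a$ to $\Omega_b$. Let $F_{ab}$ and $U_{ab}$ be the map and the operator which Theorem \ref{extension} assigns to it. The operators $U_{ab}$ and $U_a^{-1}U_b$ are given by the same pull-back formula on a small open set, so
\begin{equation}\label{cocycle}
U_{ab}=U_a^{-1}U_b
\end{equation}
by the identity theorem. By Theorem \ref{extension}(c), $\kappa_a(w)=\kappa_b(w')$ if and only if $F_{ab}(w)=w'$. The transition maps are therefore holomorphic isometries between open subsets of full measure, which proves the claim.

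The resulting space is Hausdorff, since it injects continuously into $\PP(A^2(\Omega)^*)$. It is connected, since each chart is connected and meets $\Omega$. The metrics $g_{\Omega_a}$ fit together to a K\"ahler metric on $\hO$, and in particular $\hO$ is second countable.

\smallskip
(a) The complement of $\Omega$ has measure zero in each chart, hence in $\hO$. Let $\psi\in A^2(\Omega)$. By Theorem \ref{extension}(b), the form $(U_a^{-1}\psi)\,dw_1\wedge\dots\wedge dw_n$ extends $\psi\,dz_1\wedge\dots\wedge dz_n$ to the chart $\Omega_a$. These extensions agree on overlaps because $\Omega$ is dense. So $\hO\setminus\Omega$ is negligible, and the metric constructed above is the Bergman metric of $\hO$. In the same way, Step 2 of the proof of Theorem \ref{extension} extends bounded holomorphic functions on $\Omega$ to each chart, hence to $\hO$.

\smallskip
(b) Let $a=(\Omega',f)$. We have just seen that every $\Omega_b$ is locally isometric to $\Omega'$. By \eqref{cocycle}, the projective isomorphism $[\ell]\mapsto[\ell\circ U_a]$ takes $\kappa_b$ to a chart of $\hO'$. So it maps $\hO$ holomorphically into $\hO'$, and it extends $f$ by Theorem \ref{extension}(c). The same construction for $f^{-1}$ gives the inverse map.

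\smallskip
(c) For small $|t|$, the local flow of the field is a local isometry of $\Omega$. By (b) it extends to an element $\Phi_t\in\Aut(\hO)$. By the identity theorem $\Phi_{s+t}=\Phi_s\Phi_t$ for small $s$ and $t$, so $t\mapsto\Phi_t$ extends to a homomorphism on $\mathbb R$. It is continuous, because an isometry of a connected Riemannian manifold depends continuously on its $1$-jet at one point.

\smallskip
(d) If $\Omega$ is pseudoconvex, apply Lemma \ref{maximal} to $N=\hO$ and its inclusion in $\PP(A^2(\Omega)^*)$. The set $W$ is contained in $\Omega$, so $\hO\setminus\Omega$ is pluripolar. If $g_\Omega$ is complete, then $\Omega$ is closed as well as open in $\hO$, so $\Omega=\hO$. \hfill$\Box$

\medskip

\noindent{\bf Proof of Theorem \ref{homothety}.}
Shrink $V$ so that $f$ is injective. Let $\pi:N\to\Omega$ be the universal covering, equipped with the real analytic metric $\lambda\pi^*g_\Omega$, and lift $V$ to $N$. We use Calabi's extension theorem \cite{Ca}: a holomorphic isometric immersion into $\C P^\infty$ of a connected open subset of a simply connected real analytic K\"ahler manifold extends to the whole manifold. Thus $\iota_{\Omega'}\circ f$ extends to a holomorphic map $\Phi:N\to\PP(A^2(\Omega')^*)$.

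For points of a projective Hilbert space put
\[
\delta([u],[v])=\frac{|\langle u,v\rangle|^2}{\|u\|^2\|v\|^2},
\]
so that $\delta=1$ exactly when the two points coincide. Polarizing the equality of metrics, as in Step 1 above, we get
\begin{equation}\label{diastasis}
\delta(\Phi(x),\Phi(y))=\delta(\iota_\Omega\pi(x),\iota_\Omega\pi(y))^\lambda
\end{equation}
for $x,y$ near a point of $V$. The zeros of the two sides form a proper analytic subset of $N\times\overline N$. Its complement is connected, and both sides are real analytic there. So \eqref{diastasis} holds on the complement, and everywhere by continuity. It follows that $\Phi(x)=\Phi(y)$ if and only if $\pi(x)=\pi(y)$. Hence $\Phi$ descends to an injective map on $\Omega$.

By Lemma \ref{maximal}, $f$ extends to an injective holomorphic map $F:\Omega\setminus E\to\Omega'$, with $E$ closed and pluripolar. In the same way $f^{-1}$ extends to an injective holomorphic map $G:\Omega'\setminus E'\to\Omega$, with $E'$ closed and pluripolar. The open set
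\[
W'=\{w\in\Omega'\setminus E':G(w)\notin E\}
\]
has pluripolar complement in $\Omega'$, so it is connected. The map $F\circ G$ is the identity on $f(V)$, hence on $W'$. Therefore the image of $F$ contains $W'$, and $F$ is a biholomorphism between complements of closed pluripolar sets. These sets are negligible, so the invariance of the Bergman metric gives $F^*g_{\Omega'}=g_\Omega$. Thus $\lambda=1$. \hfill$\Box$

\end{document}
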